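\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\TT}{\mathsf T^2}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ep}{\varepsilon}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

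\title[Einstein metrics beyond the toric range]{Positive Einstein metrics on closed $4$-manifolds beyond the toric range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Einstein metrics with positive Ricci curvature on $(4k+1)\CP\,\sharp\,(8k+9)\CPb$ for every $k\geq1$, and on a larger two-parameter family. These manifolds satisfy $3|\tau|=\chi+12$, so they carry no $\TT$-invariant Einstein metric. Each of them admits infinitely many non-homothetic Einstein metrics with $\lambda>0$, along which $\lambda\cdot\operatorname{diam}^2$ tends to zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Which closed simply connected $4$-manifolds carry a metric with $\Ric(g)=\lambda g$ and $\lambda>0$? The first infinite families were found very recently. Broder--Lafuente \cite{BL}, Li--Sun \cite{LS}, Ozuch \cite{Oz} and Chu--Stern \cite{CS} constructed such metrics on $\sharp_m(S^2\times S^2)$ for all $m$. Li--Sun went further and treated every connected sum $p\CP\,\sharp\,q\CPb$ whose signature and Euler characteristic satisfy
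\begin{equation}\label{eq:toric}
3|\tau|\leq\chi .
\end{equation}
All of these metrics are $\TT$-invariant, and \eqref{eq:toric} is necessary for a $\TT$-invariant Einstein metric \cite{BL,LS}. The Hitchin--Thorpe inequality, on the other hand, only requires $3|\tau|<2\chi$. To our knowledge, the only simply connected examples with $\lambda>0$ between the two bounds are, up to orientation, the five del Pezzo surfaces $\CP\,\sharp\,k\CPb$ with $4\leq k\leq8$ \cite{Ti}.

Our main theorem provides infinitely many more.

\begin{maintheorem}\label{thm:main}
For all integers $k\geq1$ and $0\leq j\leq k$, the manifold
\[
X_{k,j}:=(4k+1)\,\CP\ \sharp\ (4k+4j+9)\,\CPb
\]
admits a sequence of Einstein metrics $g_n$ with Einstein constants $\lambda_n>0$ such that $\lambda_n\operatorname{diam}(g_n)^2\to0$. In particular, it admits infinitely many pairwise non-homothetic Einstein metrics with $\lambda>0$.
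\end{maintheorem}

On $X_{k,j}$ one has $3|\tau|-\chi=12-8(k-j)$. The cases $j=k$ and $j=k-1$ therefore violate \eqref{eq:toric}, the smallest being $5\CP\,\sharp\,13\CPb$.

\begin{maincorollary}
Infinitely many homeomorphism types of closed simply connected $4$-manifolds admit an Einstein metric with $\lambda>0$ but no $\TT$-invariant Einstein metric.
\end{maincorollary}

Since $b_2^\pm>1$, none of the metrics in Theorem~\ref{thm:main} is Hermitian \cite{Le12}.

The proof starts from a rational elliptic surface with four singular fibres of type III. Away from these fibres we give it a flat metric, with very small tori over the surface of a cube. The singular fibres lie over four alternate vertices, and there we glue in ALG gravitational instantons. Over the other four vertices the metric has cone angle $3\pi/2$ along a smooth torus.

The main idea is that this cone singularity can be removed at the cost of changing the topology. Place a periodic chain of small Taub--NUT and Taub-bolt instantons along the core of $\R^2\times\TT$. Far from the core, the metric is a Kasner metric with exponents close to $(1-\ep^2,\ep,-\ep)$. It is almost flat at every scale, but its cone angle slowly decreases from $2\pi$, and equals $3\pi/2$ at a radius of order $\exp(\mathrm{const}/\ep^2)$. We attach it to the cube at that radius. A nut together with a bolt adds $3$ to both $\chi$ and $3|\tau|$, so the excess $3|\tau|-\chi=12$ of the elliptic surface survives. We do not prescribe the Einstein constant. It is positive because the area of the tori increases along the Kasner necks.

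The article is organised as follows. Section~\ref{sec:instantons} describes the instantons and their infinitesimal deformations. Section~\ref{sec:manifolds} constructs the manifolds and a finite group of symmetries. Section~\ref{sec:approx} builds a finite-dimensional family of approximate solutions, and Section~\ref{sec:linear} contains the uniform linear theory. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\subsection{Related work}
Periodic Ricci-flat metrics with a Kasner end go back to Myers \cite{My} and Korotkin--Nicolai \cite{KN}, and arise as blow-up limits of Ozuch's metrics \cite{Oz}. Anderson \cite{An} used Schwarzschild surgeries to produce almost Ricci-flat metrics. For the gluing of instantons into collapsed hyperk\"ahler backgrounds, see Gross--Wilson \cite{GW}, Foscolo \cite{Fo} and Chen--Viaclovsky--Zhang \cite{CVZ}. Our ALG caps are due to Hein \cite{He}. Cancelling a cokernel by deliberately unbalancing an approximate solution is Kapouleas' method \cite{Ka}, and we compute forces by the surface integral of Einstein--Infeld--Hoffmann \cite{EIH}. The rigidity of Taub-bolt has been studied in \cite{Ni,BGL,AA}. We prove the version we need, using ideas of Wu \cite{Wu} and LeBrun \cite{Le15}.

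\subsection{What remains open}
We do not decide whether every $p\CP\,\sharp\,q\CPb$ with $3|\tau|<2\chi$ is Einstein with $\lambda>0$. Our examples have $3|\tau|-\chi\leq12$, and we do not know whether this quantity is bounded above on positive Einstein $4$-manifolds. The congruences modulo $4$ in Theorem~\ref{thm:main} come from the symmetry we impose.

\section{Gravitational instantons}\label{sec:instantons}

\begin{notation}
Write $\delta=-\operatorname{div}$, $\delta^*\xi=\frac12\mathcal L_\xi g$ and $\cB h=\delta h+\frac12\dd\tr h$. Let $\Ein$ be the Einstein tensor and $\Delta_L$ the Lichnerowicz Laplacian. Then \cite{Be}
\begin{equation}\label{eq:basic}
\Ric'(h)+\delta^*\cB h=\tfrac12\Delta_Lh,\qquad
2\cB\delta^*\xi=\nabla^*\nabla\xi-\Ric(\xi).
\end{equation}
An estimate $T=O(f)$ for an explicit tensor, or for a solution of a linear elliptic equation, includes the corresponding scale-invariant estimates on derivatives. We fix a cutoff function $\varkappa$ with $\varkappa=0$ on $(-\infty,1]$ and $\varkappa=1$ on $[2,\infty)$, and the weight $\nu:=1/8$.
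\end{notation}

We use the standard asymptotic analysis on ALF and ALG ends (see e.g.\ \cite{HHM}). Namely, the growth rate of a solution of a Laplace-type equation can be improved until it meets an indicial root of the flat model, and the leading term is then a fibre-invariant solution on that model.

\subsection{Nuts and bolts}
Let $U,V$ be harmonic functions on a domain in $\R^3$, with $U$ bounded. Let $\eta$ be a connection form on a circle bundle, with period $2\pi a$ on the fibres and $\dd\eta=\star\dd V$. Set
\[
\cA(U,V):=e^U|\dd x|^2+e^{-U}\eta^2,\qquad
T(U):=\dd U\otimes\dd U-\tfrac12|\dd U|^2|\dd x|^2 .
\]
The Kaluza--Klein formulas give
\begin{equation}\label{eq:KK}
\Ric(\cA)=O\big(|\dd U|^2+|\dd V|^2\big),\qquad
\Ein(\cA)|_{\ker\eta}=-\tfrac12T(U)+\tfrac12e^{-2U}T(V).
\end{equation}

With $n=a/4$, consider the Ricci-flat metrics
\begin{equation}\label{eq:TB}
\frac{\dd r^2}{P}+P\eta^2+(r^2-n^2)g_{S^2},\qquad
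P=\frac{r^2-mr+n^2}{r^2-n^2},\qquad \dd\eta=-q\,\mathrm{vol}_{S^2}.
\end{equation}
We use three of them, which we call \emph{particles}:
\[
(m,q)=\tfrac a2(1,1)\ \text{(nut)},\qquad
\tfrac a2(1,-1)\ \text{(anti-nut)},\qquad
\tfrac a2(\tfrac54,-1)\ \text{(bolt)}.
\]
The first two are the Taub--NUT metric on $\R^4$. The third is Page's Taub-bolt metric on $\CP\setminus\{\mathrm{pt}\}$ \cite{Pa}. With $R=|x|=r-m/2$, each equals
\begin{equation}\label{eq:ALF}
\cA(m/R,q/R)+O(a^2/R^2)
\end{equation}
outside a compact set. Let $K$ be the Killing field tangent to the circle fibres with $\eta(K)=1$.

\begin{lemma}\label{lem:ALF}
On a particle, for each $e\in\R^3$ there is a vector field $X_e=e+O(R^{-1/2})$ with $\nabla^*\nabla X_e=0$. The map $e\mapsto\mathcal L_{X_e}g$ is an isomorphism from $\R^3$ onto the space of solutions of $\Delta_Lh=0$ with $h=O(R^{-\nu})$. These solutions are trace-free and $O(R^{-2})$.
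\end{lemma}

\begin{proof}
The horizontal lift of $e$ has Laplacian $O(R^{-3})$, and $R^{-1/2}$ is a barrier near infinity. This gives $X_e$. By \eqref{eq:basic}, $\mathcal L_{X_e}g$ lies in the kernel. It is nonzero for $e\neq0$, because Killing fields preserve the norm of the curvature and hence $r$. A bounded harmonic vector field has a limit in $\R^3\oplus\R K$. By the maximum principle, it is therefore some $X_e$ plus a multiple of $K$.

Now let $h$ be in the kernel. Its trace and divergence are harmonic and decay, so they vanish. Write $h=H/R+O(R^{-3/2})$ with $H$ constant. The divergence condition makes $H$ a multiple of $\eta^2$, and the trace condition gives $H=0$. Thus $h=O(R^{-2})$.

Taub--NUT is hyperk\"ahler, so there $h$ corresponds to a triple of $L^2$ harmonic anti-self-dual forms. The space of such forms is one-dimensional \cite{Hi}, and the lemma follows in this case.

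On Taub-bolt it suffices to show that $h$ is the Lie derivative of $g$ along a bounded vector field, which is then harmonic by \eqref{eq:basic}. We work with $g_t=g+th$ modulo $t^2$, so that $g_t$ is Ricci-flat.

\emph{Step 1: $g_t$ is conformally K\"ahler in both orientations.} At $t=0$, the Weyl curvature $W^\pm$ has a double eigenvalue and the positive simple eigenvalue $(m\pm2n)/(r\pm n)^3$. Define $f_\pm$ and $\rho_\pm$ by writing the largest eigenvalue of $W^\pm(g_t)$ as
\[
2f_\pm^3=(m\pm2n)\rho_\pm^{-3}.
\]
Fix a sign. The endomorphism $A=f^{-3}W(g_t)$ is divergence-free for $\tilde g=f^2g_t$, and \cite[\S2]{Le15} gives
\[
\tilde\nabla^*\tilde\nabla A+\tfrac12\tilde sA-6fA^2+2f|A|^2\,\mathrm{Id}=0 .
\]
Write $A=3\Omega\otimes\Omega-\mathrm{Id}+t\Theta$, where $\Omega$ is the unit eigenform and $\Theta$ is trace-free on $\Omega^\perp$. At $t=0$, the form $\Omega$ is parallel and $\tilde s=12f$ \cite{De}. The part of the equation which is trace-free on $\Omega^\perp$ is therefore
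\[
\tilde\nabla^*\tilde\nabla\Theta+18f\Theta=0 .
\]
Since $\Theta=O(R^{-1})$, the maximum principle gives $\Theta=0$. The equation $\dd^{\tilde\nabla}(\Omega\otimes\Omega)=0$ now implies $\tilde\nabla\Omega=0$.

\emph{Step 2: the Killing field.} Let $J_\pm$ be the two complex structures. Since $g_t$ is Einstein, the $\tilde g$-Hessian of $f_\pm$ is $J_\pm$-invariant. Hence $K_\pm=J_\pm\nabla\rho_\pm$ is Killing and $J_\pm$-holomorphic. Choose the signs of $J_\pm$ so that $K_\pm=K$ at $t=0$. Then $\mathcal L_Kh+\mathcal L_{\dot K_\pm}g=0$. Applying $\cB$ shows that $\dot K_\pm$ is harmonic. It is $O(R^{-1})$, so it vanishes, and $\nabla\rho_\pm=-J_\pm K$.

The vectors $J_+K$ and $J_-K$ have the same length, are orthogonal to $K$, and agree at $t=0$. Thus $\dot\rho_+-\dot\rho_-$ is constant along $K$ and $\nabla r$. It is also constant on the sphere $\{K=0\}$, where its differential vanishes. Consequently $\rho_\pm=r_t\pm n_t$ for a function $r_t$ and a constant $n_t$.

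\emph{Step 3: integration.} Off the sphere $\{K=0\}$, use $r_t$ as the radial coordinate and straighten its gradient lines, integrating from infinity. This changes $h$ by the Lie derivative along a vector field which is bounded at infinity. We obtain
\[
g_t=P_t^{-1}\dd r^2+P_t\eta_t^2+\gamma_r,\qquad \dot g=O(R^{-1}),
\]
where $\gamma_r$ is a metric on $S^2$. The structures $J_\pm$ agree on the span of $K$ and $\partial_r$, and are opposite on its complement. By integrability, the form $-\dd_{S^2}P_t^{-1}+i\partial_r\eta_t$ has type $(1,0)$ for both, so it vanishes. As $K$ is holomorphic, the conformal class of $\gamma_r$ does not depend on $r$. Closedness of the K\"ahler forms $\rho_\pm^{-2}(\dd r\wedge\eta_t\pm\mathrm{vol}_{\gamma_r})$ then gives
\[
\gamma_r=(r^2-n_t^2)\gamma,\qquad \dd\eta_t=2n_t\mathrm{vol}_\gamma .
\]
The decay of $\dot g$ forces $\gamma=g_{S^2}$, and the Euler number forces $n_t=n$. So $\dot\eta$ is exact, and we remove it by a bounded vertical field. Ricci-flatness gives $P_t$ the form in \eqref{eq:TB}, and $m$ is unchanged by the definition of $\rho_\pm$.

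Thus $h=\mathcal L_Yg$ off the sphere, with $Y$ bounded at infinity. Since $\nabla^2Y$ is a linear expression in $Y$ and $\nabla h$, the field $Y$ is also bounded near the sphere. Being harmonic, it extends smoothly across it.
\end{proof}

\subsection{The cap}\label{sec:cap}
Let $\mathcal C\to\C$ be the relatively minimal elliptic surface $y^2=x^3+tx$. Its smooth fibres are square tori. Its only singular fibre has type III, that is, it consists of two tangent spheres. Three commuting automorphisms act on $\mathcal C$:
\begin{itemize}
\item the fibrewise inversion $\iota$;
\item the translation $\sigma$ by the section $x=y=0$, which exchanges the two spheres and acts on $\C/\Z[i]$ as translation by $(1+i)/2$;
\item the map $(t,x,y)\mapsto(\zeta t,\zeta^2x,y)$, where $\zeta=e^{2\pi i/3}$.
\end{itemize}
The substitution $(t,x,y)=(\mu^4,\mu^2x',\mu^3y')$ trivialises the fibration over $\mu\neq0$. The \emph{flat model} is the resulting local product of a square torus with the cone $|t|^{-1/2}|\dd t|^2$ of angle $3\pi/2$. On it, the third automorphism is parallel transport through $4/3$ of a turn.

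The surface $\mathcal C$ is the complement of a fibre of type III$^*$ in an isotrivial rational elliptic surface, so the following is a case of \cite[Theorems 1.3 and 1.5]{He}.

\begin{theorem}[Hein]\label{thm:Hein}
There is a complete hyperk\"ahler metric on $\mathcal C$, with holomorphic symplectic form a constant multiple of $\dd t\wedge\dd x/y$, which differs from the flat model by $O(r^{-\gamma})$ for some $\gamma>0$. Here $r$ is the radius on the cone.
\end{theorem}

We may take this metric to be invariant under the three automorphisms. Indeed, Hein solves a Monge--Amp\`ere equation for a bounded potential, starting from a K\"ahler form which equals the model near infinity. The two torsion sections define an invariant relatively ample line bundle. Give it an invariant fibrewise positive Hermitian metric whose curvature near infinity is the flat fibre form. Adding a large invariant form from the base produces an invariant starting form. The bounded potential is unique up to a constant because $\mathcal C$ is parabolic, so it is invariant too.

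We call this invariant metric the \emph{cap}. A tensor is called \emph{invariant} if it is preserved by the finite symmetry group of the space on which it is defined.

\begin{lemma}\label{lem:roots}
Consider a flat torus bundle over a cone of angle $2\pi\beta$, with its local product metric, in one of the following situations.
\begin{enumerate}
\item[(a)] We have $3/4\leq\beta\leq1$, the monodromy is a translation, and the symmetries are generated by $\iota$ and parallel transport through a third of a turn.
\item[(b)] The bundle is the flat model of the cap.
\end{enumerate}
Restrict $\nabla^*\nabla$ to invariant tensors which are constant along the fibres. On $1$-forms it has no indicial root in $(-1,1)$. On symmetric $2$-tensors its only root in $(-1,1)$ is $0$, with solutions $E+E'\log r$. In case \textup{(a)}, $E$ and $E'$ range over the $4$-dimensional space spanned by the horizontal metric and the parallel vertical tensors. In case \textup{(b)}, they range over the span of the horizontal and vertical metrics, and there is no other root in $(-2,2)$.
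\end{lemma}

\begin{proof}
Invariance under $\iota$ removes vertical $1$-forms and mixed $2$-tensors. Consider a horizontal component of spin $d\in\{0,1,2\}$ whose coefficient in the polar frame has angular frequency $l$. Its roots are $\pm(l/\beta+d)$, and invariance gives $l\in3\Z$. Vertical components behave as scalars with $l\in3\Z$, except for the trace-free ones in case (b). These change sign under a full turn and are periodic under $4/3$ of a turn, so $l\in\frac32+3\Z$.
\end{proof}

\begin{lemma}\label{lem:ALG}
On the cap, the invariant solutions of $\Delta_Lh=0$ with $h=O(r^\nu)$ form a space of dimension at most two.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:roots}, $h=E+E'\log r+O(r^{-\gamma'})$ for some $\gamma'>0$. The harmonic function $\tr h$ has no flux at infinity, so $\tr E'=0$. The harmonic $1$-form $\delta h$ decays and hence vanishes, so $E'$ has no horizontal part. Thus $E'=0$, and it suffices to show that $E=0$ implies $h=0$.

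If $E=0$, then $h=O(r^{-3/2})$ and $h$ is trace-free. It corresponds to a triple of harmonic anti-self-dual forms. These are $\sigma$-invariant, because $\sigma$ preserves the hyperk\"ahler structure. Let $\phi$ be one of them. The $1$-form $\star\dd\phi$ is harmonic and decays, so $\phi$ is closed.

The group $H_2(\mathcal C)$ is generated by the two spheres. The integrals of $\phi$ over them are equal, and their sum is the integral over a fibre, which is zero by decay. So $\phi$ is exact. On the cross-section at radius $r$, the first nonzero Hodge eigenvalue is at least $cr^{-2}$. Stokes' theorem therefore bounds the integral of $|\phi|^2\,\dd v=-\phi\wedge\phi$ over the enclosed region by $Cr\|\phi\|^2_{L^2(\text{cross-section})}=O(r^{-1})$. Hence $\phi=0$.
\end{proof}

\section{The manifolds and their symmetries}\label{sec:manifolds}

From now on $k$ and $j$ are fixed, and all constants may depend on them.

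\subsection{A flat fibration over the cube}
Identify $\mathbb{CP}^1$ conformally with the surface of a cube of edge length $3$. Colour the vertices alternately black and white. Let $f_4(s_0,s_1)$ be a quartic vanishing at the black vertices, and let
\[
Y:\quad y^2=x^3+f_4(s)\,x
\]
be the associated relatively minimal rational elliptic surface. Then $Y\cong\CP\,\sharp\,9\CPb$.

The binary tetrahedral group multiplies $f_4$ by a character $\psi$ of order three. It acts on $Y$ by $(s,x,y)\mapsto(\gamma s,\psi(\gamma)^2x,y)$. The element $-1$ acts as $\iota$, and the action commutes with the translation $\sigma$ by the section $x=y=0$.

In suitable coordinates $f_4=s_1(s_0^3+s_1^3)$, and $\gamma=\operatorname{diag}(\zeta,\zeta^{-1})$ has $\psi(\gamma)=\zeta^{-1}$. At the black vertex $s_1=0$, this element acts like the third automorphism of \S\ref{sec:cap}. At the white vertex $s_0=0$, it fixes $x/s_1^2$ and $y/s_1^3$, so it acts trivially on the fibre.

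We need to twist $Y$. Remove the four white fibres and pull back to the double cover of the base branched at the white vertices. Then divide by the product of $\sigma$ and the deck transformation. Call the result $Y^\sigma$. The lifts of the binary tetrahedral group form a finite group $\Gamma$ acting on $Y^\sigma$, in which the deck transformation acts as $\sigma$.

Off the singular fibres, $Y^\sigma$ is a flat bundle with fibre $\C/\Z[i]$. Near a black vertex it is equivariantly the flat model of the cap. Around a white vertex its monodromy is $\sigma$, and the stabiliser in $\Gamma$ is generated by $\iota$ and parallel transport through a third of a turn.

\subsection{Periodic chains}\label{sec:chain}
Use cylindrical coordinates $(r,\varphi,z)$ on $\R^3$. Choose points $x_i$, $i\in\Z$, on the axis, at heights satisfying
\begin{equation}\label{eq:positions}
z_i<z_{i+1},\qquad z_{i+2k}=z_i+k,\qquad z_{-i}=-z_i .
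\end{equation}
The free parameters are $\mathbf z=(z_1,\dots,z_{k-1})$. Assign a nut to each odd $i$, and a bolt or an anti-nut to each even $i$. Do this periodically and symmetrically under $i\mapsto-i$, with $j$ bolts in each period.

Let $U$ and $V$ be the periodic harmonic functions with poles $m_i/|x-x_i|$ and $q_i/|x-x_i|$. The total charge of a period is zero, so we can normalise them by
\begin{equation}\label{eq:far}
U=-2\alpha\log r+O(ae^{-cr}),\quad V=O(ae^{-cr})\quad(r\geq1),\qquad
\alpha:=\Big(1+\frac j{8k}\Big)a .
\end{equation}
Take the circle bundle over $\R^3\setminus\{x_i\}$ with connection $\eta$ and curvature $\star\dd V$. The translation $z\mapsto z+k$ lifts to a map preserving $\eta$. The lift is unique up to a rotation of the fibres through $\theta$ turns, where $\theta\in\R$ will be a parameter. Divide by this lift and fill in each puncture with its particle. We call the resulting manifold $N$ a \emph{chain}.

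The reflection $z\mapsto-z$ lifts to an involution $\iota$ of $N$ with $\iota^*\eta=-\eta$. As $r\to\infty$, the connection converges exponentially to a flat one. So the end of $N$ is a flat torus bundle over the $(r,\varphi)$-plane, with fibre metric $G_0=\eta^2+\dd z^2$.

To find its monodromy, consider the flux of $\star\dd V$ through a plane $z=\mathrm{const}$. This flux is odd in $z$ and jumps by $2\pi a$ at $z=0$, so it equals $\pm\pi a$ for small $z\neq0$. The monodromy is therefore a half-turn of the circle fibre. The rotations about the axis lift to $N$ and commute with $\iota$ if we choose the lift which is parallel transport at infinity. The symmetry group of $N$ is generated by $\iota$ and the lifted rotation through $2\pi/3$.

Define the \emph{forces}
\begin{equation}\label{eq:force}
F_i(\mathbf z):=\sum_{l\neq i}(m_im_l-q_iq_l)\,\frac{\partial}{\partial z_i}\frac1{|z_i-z_l|},
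\end{equation}
where the derivative is taken with $z_l$ fixed. Note that $a^{-2}F_i$ does not depend on $a$.

\begin{lemma}\label{lem:balance}
If $k\geq2$, there is a closed ball $\mathcal Z$ of configurations \eqref{eq:positions}, with centre $\mathbf z^*$, such that $\sum_{i=1}^{k-1}F_i(\mathbf z)(z_i-z_i^*)>0$ on $\partial\mathcal Z$.
\end{lemma}

\begin{proof}
The coefficients $m_im_l-q_iq_l$ are nonnegative. They are positive for neighbours, whose charges are opposite. Sum $(m_im_l-q_iq_l)\big(|z_i-z_l|^{-1}-2|i-l|^{-1}\big)$ over all pairs $i<l$ modulo the period. The sum converges to a strictly convex function of $\mathbf z$, which tends to infinity when two neighbours collide. Its gradient is $2(F_1,\dots,F_{k-1})$. Take $\mathbf z^*$ to be its minimum.
\end{proof}

For $k=1$ we let $\mathcal Z$ be the unique configuration.

\subsection{The diffeomorphism type}
Choose a primitive vector $w$ in the lattice $\Z[i]$ with $w\equiv1+i\pmod2$, and complete it to a basis $(w,w')$. Identify a fibre of the end of $N$ with $\C/\Z[i]$ so that the circle corresponds to $w$, the period to $w'$, and $\iota$ to $-1$. The half-turn of the circle then becomes $\sigma$.

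Parallel transport now identifies the end of $N$ equivariantly with a punctured neighbourhood of a white vertex in $Y^\sigma$. Using $\Gamma$, attach a copy of $N$ at each white vertex. This gives a closed $\Gamma$-manifold $X$, which we orient by $Y$. We are still free to reverse the angle $\varphi$ in the identification.

\begin{proposition}\label{prop:topology}
For one of the two directions of $\varphi$, the manifold $X$ is diffeomorphic to $X_{k,j}$.
\end{proposition}

\begin{proof}
Enclose each pair $x_{2i},x_{2i+1}$ in a ball. The part of $N$ over this ball is the complement of a tube around a free orbit in a closed circle-manifold $M$. Here $M=S^4$ if $x_{2i}$ is an anti-nut, and $M$ is $\CP$ or $\CPb$ if it is a bolt. The orientation is the same for all bolts, and we choose the direction of $\varphi$ which gives $\CPb$.

Replace each of these $4k$ pieces by $S^1\times D^3$. The resulting manifold $X_0$ agrees with $Y$ away from a disc containing the white vertices and no black one, and it is a torus bundle over that disc. Removing and regluing a neighbourhood of a regular fibre does not change the diffeomorphism type of a rational elliptic surface \cite[\S8.3]{GS}. Hence $X_0\cong Y$.

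We recover $X$ from $X_0$ by summing with each $M$ along a circle. In a simply connected $4$-manifold every circle can be isotoped into a ball. So each such sum is the connected sum with $M$ and an $S^2$-bundle over $S^2$. As $Y$ has a $\CPb$ summand, the bundle may be replaced by $\CP\,\sharp\,\CPb$. Therefore
\[
X\cong Y\ \sharp\ 4j\,\CPb\ \sharp\ 4k\,(\CP\,\sharp\,\CPb)=X_{k,j}.\qedhere
\]
\end{proof}

\section{Approximate solutions}\label{sec:approx}

The small parameter of the construction is
\[
\ep:=\frac{\log(4/3)}{\log|w|},
\]
and $o(1)$ refers to $|w|\to\infty$. We will choose $\alpha\in[\ep/2,2\ep]$ and $\theta$ in Lemma~\ref{lem:match}. The free parameters are $\mathbf z\in\mathcal Z$ and
\begin{align*}
u&=(u_0,u')\in\R\times\operatorname{Sym}_2(\R),& |u|&\leq\ep^{7/4},\\
v&=(v_0,v_1,v')\in\R^2\times\operatorname{Sym}_2(\R),& |v|&\leq\ep^{3/4}.
\end{align*}
They will measure mismatches at the two ends of a neck. For each $(u,v,\mathbf z)$ we define a $\Gamma$-invariant metric $g$ and $1$-form $W$ on $X$ such that $\Ric(g)+\delta^*W$ is small. All estimates are uniform in the parameters.

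\subsection{The necks}
In the coframe $(\eta,\dd z)$ of the torus fibre, set
\[
M:=\alpha\operatorname{diag}(1,-1)+u',\qquad p:=\sqrt{1-\tr M^2},\qquad\beta:=1-\alpha+u_0 .
\]
On the flat torus bundle over the $(s,\varphi)$-plane, define
\begin{equation}\label{eq:neck}
\begin{gathered}
g_K:=\dd s^2+\beta^2s^{2p}\dd\varphi^2+G(s),\qquad G(s):=G_0(s^{2M}\cdot,\cdot),\\
W_K:=(p+\tr M-1)\,\dd\log s .
\end{gathered}
\end{equation}
A metric $\dd s^2+\sum s^{2p_i}\dd y_i^2$ with $\sum p_i^2=1$ has Ricci eigenvalues $(\sum p_l-1)s^{-2}(1,-p_1,-p_2,-p_3)$. Hence
\[
\Ric(g_K)+\delta^*W_K=0 .
\]
These steady solitons are Mueller's solutions \cite{Mu}. They have one more parameter than the Kasner metrics, and we need it to cancel a cokernel.

The neck will end at the radius $S$ defined by
\[
\beta S^{p-1}=\tfrac34(1+v_0).
\]
Since $1-p=(1+o(1))\alpha^2$, we have $\log S=(\log\frac43+o(1))\alpha^{-2}$.

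\begin{lemma}\label{lem:match}
For small $\ep$ there are $\alpha=(1+o(1))\ep$ and $\theta\in\R$, depending continuously on the parameters, such that $G(S)=G_1(e^{2v'}\cdot,\cdot)$ for a multiple $G_1$ of the standard metric on $\C/\Z[i]$.
\end{lemma}

\begin{proof}
The conformal class of a flat metric on the fibre is determined by the two numbers $\|w\|^2/\text{area}$ and $\langle w,w'\rangle/\|w\|^2$. For $G(S)$, changing $\theta$ translates the second number and fixes the first. So only the first has to be matched.

Let $\pm\mu$ be the eigenvalues of the trace-free part of $M$, with $\mu>0$. Let $\vartheta=O(\ep^{3/4})$ be the angle between $w$ and the $\mu$-eigenline. The equation to be solved is
\[
\log\frac{2\pi a}k+\log\big(S^{2\mu}\cos^2\vartheta+S^{-2\mu}\sin^2\vartheta\big)=2\log|w|+O(|v'|),
\]
and its right-hand side does not depend on $\alpha$. On $[\ep/2,2\ep]$ we have $\mu=(1+o(1))\alpha$, $\partial_\alpha\mu=1+o(1)$ and $\partial_\alpha(1-p)=(2+o(1))\alpha$. The left-hand side is therefore $(2\log\frac43+o(1))/\alpha$, with derivative $-(2\log\frac43+o(1))/\alpha^2$. The equation has a unique solution, which has the stated properties.
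\end{proof}

Call a quantity \emph{negligible} if it is $O(e^{-c/\ep^2})$ for some $c>0$. The fibre at radius $s\geq1$ has diameter at most $Cs^{2\ep}$. If $\ell$ denotes the diameter of $G_1$, then $\ell/S$ is negligible and $\log(S/\ell)=O(\ep^{-2})$.

\subsection{Gluing the pieces}\label{sec:gluing}
We work outwards from the particles.

\emph{The particles.} Fix $R_0>0$ small compared with $1$ and with the distances between the $x_i$. With $R=|x-x_i|$, write
\[
U=m_i/R+U_i+U',\qquad V=q_i/R+V_i+V',
\]
where $U_i,V_i=O(a)$ are constants and $U',V'=O(aR)$. Let $\cA_i:=\cA(U-U',V-V')$. Its connection is $\eta$ minus the radial primitive of $\star\dd V'$, which is $O(aR)$.

Let $g_i$ be the particle with circle length $2\pi ae^{-U_i/2}$, written in the coordinates $e^{U_i/2}(x-x_i)$. By \eqref{eq:ALF}, $g_i=\cA_i+O(a^2/R^2)$. On $R\leq R_0$ put
\begin{equation}\label{eq:nearparticle}
g:=g_i+k_i,\qquad k_i:=\varkappa(R/10a)\,\big(\cA(U,V)-\cA_i\big)=O(aR).
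\end{equation}
On $R_0\leq R\leq2R_0$ this differs from $\cA(U,V)$ by $O(a^2)$, and we interpolate between the two. Here $W=0$.

\emph{The chain.} On the rest of $\{r\leq r_1\}$, where $r_1:=(\log\ep)^2$, put
\[
g:=\cA(U,V)+k_u,\qquad W:=\tr u'\ \dd\big(\varkappa(r)\log r\big),
\]
where
\[
k_u:=2\varkappa(r)\log r\,\big(u_0(\dd r^2+r^2\dd\varphi^2)+u'\big)
\]
and $u'$ is regarded as a quadratic form in $(\eta,\dd z)$. Set $s=r^\beta/\beta$. By \eqref{eq:far}, on $r_1\leq r\leq2r_1$ we have $g-g_K=O(\ep^2\log^2r_1)$ and $W-W_K=O(\ep^2/r)$. Interpolate there, and continue with $(g_K,W_K)$.

\emph{The cube.} On the smooth fibres of $Y^\sigma$, consider the flat metric $g_F=g_H+G_1$. Here $g_H$ is the metric of the cube, with lengths multiplied by $(1+v_0)e^{-v_1}S$. Let $\varrho$ be the distance to a white vertex on the unscaled cube, and set $s=S\varrho^{1+v_0}$. On $\frac12\leq\varrho\leq1$, Lemma~\ref{lem:match} and the definition of $S$ give
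\[
g_K=g_F+2\big((v_0\log\varrho+v_1)g_H+v'\big)+O(\ep).
\]
With $\bar\varkappa:=1-\varkappa(2\varrho)$, put
\[
g:=\bar\varkappa g_K+(1-\bar\varkappa)g_F,\qquad W:=\bar\varkappa W_K+\tr v'\,\dd\bar\varkappa .
\]
On this annulus, $g=g_F+k_v+O(\ep)$ with
\[
k_v:=2\bar\varkappa\,\big((v_0\log\varrho+v_1)g_H+v'\big).
\]

\emph{The caps.} Scale the cap so that its asymptotic fibre is $G_1$. Use it over the disc of radius $\frac12$ about each black vertex of the unscaled cube, and interpolate to $g_F$ between the radii $\frac12$ and $1$. The two metrics differ there by $O((\ell/S)^\gamma)$, which is negligible. Here $W=0$.

\subsection{Weighted spaces}
Choose a smooth invariant scale function $\fr$ on $X$ which is comparable to
\begin{itemize}
\item $a+R$ near a particle, and $1+r$ on the rest of a chain;
\item $s$ on a neck, with $\fr=s$ away from the ends of the neck;
\item $\ell$ plus the distance to the singular fibres on the remainder of $X$.
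\end{itemize}
The curvature of $g$ and its derivatives are uniformly bounded at the scale $\fr$. We measure local H\"older norms in the metric $\fr(x)^{-2}g$, after pulling back by the exponential map to a ball of fixed small radius. Schauder estimates are then uniform, although $g$ is collapsed.

Let $s_*:=\ep^4\sqrt S$ and define the continuous weight
\[
\omega:=\begin{cases}\ep^{7/4}\,\fr^{-\nu}&\text{on the chains and where }s\leq s_*,\\ \ep^{3/4}\,(\fr/S)^{\nu}&\text{elsewhere.}\end{cases}
\]
Then $\sup\omega=o(1)$, and $\omega$ is negligible at $s=s_*$. For invariant symmetric $2$-tensors, set
\[
\|h\|:=\sup_X\omega^{-1}|h|_{C^{2,1/2}},\qquad \|f\|':=\sup_X\fr^2\omega^{-1}|f|_{C^{0,1/2}},
\]
where tensors are represented by their components in $g$-orthonormal frames.

Define $o_u:=\frac12\nabla^*\nabla k_u$ and $o_v:=\frac12\nabla^*\nabla k_v$, using the flat Laplacian on components. They are supported in $\{1\leq r\leq2\}$ and $\{\frac12\leq\varrho\leq1\}$ respectively. We extend them $\Gamma$-invariantly.

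\begin{proposition}\label{prop:error}
We have $\|\Ric(g)+\delta^*W-o_u-o_v\|'=o(1)$.
\end{proposition}

\begin{proof}
Near a particle, $\cA(U,V)-\cA_i$ is a solution of the flat linearised equation of size $O(aR)$, up to an error $O(a^2)$. The linearised Ricci operator of $g_i$ differs from the flat one by terms of relative size $O(a/R)$. Hence
\begin{equation}\label{eq:errorparticle}
\Ric'_{g_i}(k_i)=O(a^2\fr^{-2}),\qquad \Ric(g)=\Ric'_{g_i}(k_i)+O(a^2)
\end{equation}
on $R\leq R_0$. The cutoff at $R\sim a$ contributes $O(1)$, which is within the first bound.

The $1$-forms $\tr u'\,\dd(\varkappa\log r)$ and $\tr v'\,\dd\bar\varkappa$ are the flat Bianchi operators of $k_u$ and $k_v$. By \eqref{eq:basic} and \eqref{eq:KK}, the error on $\{r\leq2r_1\}$ is therefore $O(\ep^2\fr^{-2}\log^2r_1)$. This has norm $o(1)$.

The error vanishes on the necks and in the interior of the caps. It is $O(\ep S^{-2})$ on $\frac12\leq\varrho\leq1$, and a negligible multiple of $S^{-2}$ where the caps are attached. In both places $\omega$ is comparable to $\ep^{3/4}$.
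\end{proof}

\section{Linear theory}\label{sec:linear}

We now invert $\Delta_L$ uniformly, modulo a finite-dimensional space whose directions match the parameters and the Einstein constant.

On the particle $g_i$, let $X_i$ be the harmonic vector field asymptotic to $\partial_z$. Put $e_i:=\mathcal L_{X_i}g_i=O(a\fr^{-2})$. By Lemma~\ref{lem:ALF} and the threefold rotation, $e_i$ spans the invariant decaying kernel when $1\leq i\leq k-1$. For $i=0$ and $i=k$ this kernel is zero, because $\iota$ preserves the particle and reverses $\partial_z$.

For $c\in\R^{k-1}$, let $o_c$ be the invariant extension of $\sum_ic_i(1-\varkappa(R/10a))\,e_i$. Define
\[
\mathcal O:=\{o_{\dot u}+o_{\dot v}+o_c+\lambda g:\ \dot u\in\R^4,\ \dot v\in\R^5,\ c\in\R^{k-1},\ \lambda\in\R\}.
\]
We norm $\mathcal O$ by the sum of the $\|\cdot\|'$-norms of the four terms. It has dimension $k+9$.

Let $\mathcal H$ be the space of invariant $C^{2,1/2}$ tensors $h$ which satisfy the following $k+9$ linear conditions.
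\begin{enumerate}
\item[(i)] The tensor $h$ is $L^2$-orthogonal to every $o_c$.
\item[(ii)] Average the horizontal trace and the three vertical components of $h$ over the cross-sections of a neck, in a parallel frame. These four functions of $s$ vanish at $s_*$, together with their first derivatives.
\item[(iii)] On a cap, rescaled to unit size, $h$ is orthogonal to two fixed compactly supported tensors. They are chosen so that no nonzero solution in Lemma~\ref{lem:ALG} is orthogonal to both.
\end{enumerate}

\begin{proposition}\label{prop:linear}
For small $\ep$, the map $(h,o)\mapsto\frac12\Delta_Lh-o$ is an isomorphism from $\mathcal H\oplus\mathcal O$ onto the invariant $C^{0,1/2}$ tensors. Its inverse is bounded independently of $\ep$ and of the parameters.
\end{proposition}

\begin{proof}
The map is Fredholm of nonnegative index, so it suffices to prove a uniform lower bound. Suppose instead that, along a sequence $\ep\to0$, we have
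\[
\|h\|+\|o\|=1,\qquad \|\tfrac12\Delta_Lh-o\|'\to0 .
\]
Given base points $x$, rescale the metric by $\fr(x)^{-2}$ and the components of $h$ by $\omega(x)^{-1}$. A subsequence converges in $C^2_{\mathrm{loc}}$, on local covers where the fibres collapse. The limit is invariant, is constant along the collapsed fibres, and is bounded by the limit of the weight. We show that it vanishes in every case, together with the part of $o$ which survives in the limit.

\emph{A particle.} The limit satisfies $\frac12\Delta_Lh=o_c$ and $h=O(R^{-\nu})$. Pair the equation with $e_i=O(R^{-2})$. There is no boundary term, so $c_i=0$. Lemma~\ref{lem:ALF} and (i) then give $h=0$.

\emph{The range $a\ll R\ll1$.} The components of $h$ are harmonic on $\R^3\setminus\{0\}$ and bounded by $CR^{-\nu}$. They vanish.

\emph{A chain.} The components of $h-k_{\dot u}$ are harmonic on $\R^2\times(\R/k\Z)$, since the singularities at the $x_i$ are removable. They grow at most logarithmically, so they are constant. As $h=O(r^{-\nu})$, we get $\dot u=0$ and $h=0$.

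\emph{A neck, with $1\ll s\ll S$.} Since $M\to0$, the limit space is as in Lemma~\ref{lem:roots}(a). If $s(x)/s_*$ tends to $0$ or $\infty$, then $|h|\leq Cs^{-\nu}$ or $|h|\leq Cs^{\nu}$ on the whole cone, and $h=0$. Otherwise $|h|\leq C(s^\nu+s^{-\nu})$. Then $h=E+E'\log s$, which vanishes by (ii).

\emph{The cube.} The limit $h$ tends to zero at all eight vertices, and $h':=h-k_{\dot v}$ satisfies $\frac12\nabla^*\nabla h'=\lambda g_F$. The vertical trace of $h'$ is bounded and has constant Laplacian, so $\lambda=0$. The horizontal trace is then harmonic. It is bounded at the black vertices and has the same logarithmic coefficient at the four white ones. Its total flux is zero, so $\dot v_0=0$.

Now $|h'|^2$ is bounded and subharmonic on a punctured sphere, and hence constant. It tends to zero at the black vertices, so $h'=0$. The decay of $h$ at the white vertices gives $\dot v=0$ and $h=0$.

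\emph{The range $\ell\ll\fr\ll S$ in a cap.} The limit space is as in Lemma~\ref{lem:roots}(b), and $|h|\leq Cr^\nu$ on the whole cone. So $h=0$.

\emph{A cap.} Here $\Delta_Lh=0$ and $h=O(r^\nu)$, so $h=0$ by (iii).

The cases of the particles, the chain and the cube show that $\|o\|\to0$. Choosing $x$ where $|h|/\omega$ is largest shows that $\sup|h|/\omega\to0$. The Schauder estimates now give $\|h\|\to0$, a contradiction.
\end{proof}

The same argument controls the gauge.

\begin{lemma}\label{lem:gauge}
Let $\ep$ be small and let $h$ be smooth and invariant, with $\|h\|\leq1$. If an invariant $1$-form $\xi$ satisfies $\nabla^*\nabla\xi=\Ric(\xi)$ for the metric $g+h$, then $\xi=0$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $\ep\to0$, and rescale at a maximum point of $\fr^\nu|\xi|$. Since $\sup\omega\to0$, we obtain a nonzero invariant harmonic $1$-form with $|\xi|\leq C\fr^{-\nu}$ on one of the limit spaces above.

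On a particle, a chain or a cap, this form has only removable singularities and decays at infinity. It vanishes by the maximum principle. On $\R^3\setminus\{0\}$ and on the cones, it vanishes because $-\nu$ is not an indicial root. On the cube it tends to zero at the vertices by Lemma~\ref{lem:roots}, and the maximum principle applies again.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first solve the gauged equation modulo $\mathcal O$. We then choose the parameters so that only the term $\lambda g$ remains, and finally determine the sign of $\lambda$.

\subsection{Solving modulo obstructions}
Define
\[
\mathcal E(h):=\Ric(g+h)+\delta^*_{g+h}(W+\cB_gh).
\]

\begin{proposition}\label{prop:solve}
For small $\ep$ there are a smooth $h\in\mathcal H$ and coefficients $(\dot u,\dot v,c,\lambda)$, depending continuously on $(u,v,\mathbf z)$, such that
\begin{equation}\label{eq:modulo}
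\mathcal E(h)=\lambda(g+h)+o_{u+\dot u}+o_{v+\dot v}+o_c .
\end{equation}
Moreover $\|h\|=o(1)$, $|\dot u|=o(\ep^{7/4})$, and $|\dot v|+|\lambda|S^2=o(\ep^{3/4})$.
\end{proposition}

\begin{proof}
By \eqref{eq:basic}, $\mathcal E(h)=\mathcal E(0)+\frac12\Delta_Lh+\mathcal N(h)$, where each term of $\mathcal N$ is at least quadratic in $h$ or contains $W$. On the unit ball, $\mathcal N$ has Lipschitz constant $O(\sup\omega+\sup\fr|W|)=o(1)$ from $\|\cdot\|$ to $\|\cdot\|'$. The same holds for the term $\lambda h$, since $\|\lambda g\|'$ is comparable to $|\lambda|S^2\ep^{-3/4}$.

By Propositions~\ref{prop:error} and~\ref{prop:linear}, the contraction principle gives a unique solution in the unit ball of $\mathcal H\oplus\mathcal O$, and its norm is $o(1)$. The equation is elliptic, so $h$ is smooth. For fixed $w$, the manifolds with nearby parameters can be identified equivariantly so that all data vary continuously. The fixed point then varies continuously too.
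\end{proof}

\subsection{Balancing}
The coefficients $c_i$ are determined by the forces \eqref{eq:force}.

\begin{lemma}\label{lem:force}
There are positive numbers $b_i$, continuous in the parameters, such that $b_ic_i=F_i(\mathbf z)+o(a^2)$ for $1\leq i\leq k-1$.
\end{lemma}

\begin{proof}
On $R\leq R_0$ we have $g=g_i+k_i$, and $W$, $o_{u+\dot u}$ and $o_{v+\dot v}$ vanish. Pair \eqref{eq:modulo} with $(1-\varkappa(2R/R_0))\,e_i$ in the metric $g_i$, and divide by the circle length $2\pi a$. Volume integrals then behave like $\int_a^{R_0}R^2\,\dd R$.

The term $o_c$ gives a positive multiple of $c_i$, and the term containing $\lambda$ is negligible. Recall that $|h|\leq C\ep^{7/4}\fr^{-\nu}$, that $e_i=O(a\fr^{-2})$, and that $a$ is comparable to $\ep$. The terms containing $h$ are estimated as follows.
\begin{itemize}
\item The Lichnerowicz Laplacian of $g_i$ annihilates $e_i$. After integration by parts it contributes $O(\ep^{7/4}a)$.
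\item The terms involving both $k_i$ and $h$ contribute $O(\ep^{7/4}a^{2-\nu})$.
\item The terms quadratic in $h$ contribute $O(\ep^{7/2}a^{-2\nu})$.
\end{itemize}
All three are $o(a^2)$.

It remains to consider $\Ric(g)$. By \eqref{eq:errorparticle}, we may replace it by $\Ric'_{g_i}(k_i)$ and restrict the integral to $R\leq\sqrt a$, at a cost of $O(a^{5/2})$. The tensor $e_i$ is trace-free and $\Ein'_{g_i}(k_i)$ is divergence-free. So the integral equals
\[
\frac2{2\pi a}\int_{R=\sqrt a}\Ein'_{g_i}(k_i)(X_i,\mathbf n),
\]
where $\mathbf n$ is the outward normal. On this hypersurface, $X_i=\partial_z+o(1)$ and
\[
\Ein'_{g_i}(k_i)=\Ein(\cA(U,V))-\Ein(\cA_i)+O(a^3R^{-3}+a^2).
\]
The flux of $T(U)(\partial_z,\cdot)$ through a small sphere about $x_i$ is $-4\pi m_i\partial_zU'(x_i)$, and likewise for $V$. By \eqref{eq:KK}, the integral is therefore
\[
4\pi\big(m_i\partial_zU'(x_i)-q_i\partial_zV'(x_i)\big)+o(a^2)=4\pi F_i(\mathbf z)+o(a^2).\qedhere
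\]
\end{proof}

\begin{proposition}\label{prop:einstein}
For small $\ep$ the parameters can be chosen so that $\Ric(g+h)=\lambda(g+h)$ and $W+\cB_gh=0$.
\end{proposition}

\begin{proof}
Consider the continuous map
\[
(u,v,\mathbf z)\longmapsto\big(u+\dot u,\ v+\dot v,\ (b_ic_i)_i\big)
\]
on the product of the three parameter balls. By Proposition~\ref{prop:solve} and Lemmas~\ref{lem:balance} and~\ref{lem:force}, each component points strictly outwards on the boundary of its own ball. By Brouwer's theorem, the map has a zero.

At such a zero, the metric $\hat g=g+h$ and the $1$-form $\xi=W+\cB_gh$ satisfy $\Ric(\hat g)+\delta^*_{\hat g}\xi=\lambda\hat g$. Apply $\cB_{\hat g}$. The contracted Bianchi identity and \eqref{eq:basic} give $\nabla^*\nabla\xi=\Ric(\xi)$, so $\xi=0$ by Lemma~\ref{lem:gauge}.
\end{proof}

\subsection{The sign of the Einstein constant}
Proposition~\ref{prop:solve} only bounds $|\lambda|$. We read off the sign in the middle of the necks, where $h$ is negligible.

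\begin{proposition}\label{prop:sign}
For the metric of Proposition~\ref{prop:einstein}, $C^{-1}\ep^2\leq\lambda S^2\leq C\ep^2$.
\end{proposition}

\begin{proof}
At $s=s_*$ we have $W_K=-\cB_gh$. So $p+\tr M-1$ is negligible, and
\begin{equation}\label{eq:trace}
\tr M=(1+o(1))\,\ep^2 .
\end{equation}

Let $\mathcal D\subset X$ be the region over the cube bounded by the hypersurfaces $\{s=s_*\}$ in the necks and the hypersurfaces at radius $\sqrt{\ell S}$ in the caps. It is a flat torus bundle over a surface $\Sigma$, and the diameter of each fibre is a negligible multiple of $\fr$. Let $\bar g$ be the fibrewise average of $g+h$. Since $g+h$ is bounded in the scale-invariant $C^{2,1/2}$ norm, $\bar g-(g+h)$ is negligible in the scale-invariant $C^2$ norm.

The metric $\bar g$ is $\iota$-invariant, so it has no mixed terms. For such a metric, the area $\rho$ of the fibres satisfies $\Delta_\Sigma\rho=-\rho\tr_{\mathcal V}\Ric(\bar g)$, where the trace is taken over the fibre directions (see \cite[\S2]{Oz}). Thus
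\begin{equation}\label{eq:area}
-\Delta_\Sigma\rho=2\lambda\rho+O(e^{-c/\ep^2})\,\rho\,\fr^{-2}.
\end{equation}

For $g_K$ the fibre area is proportional to $s^{\tr M}$, and $\tr M\cdot\log S$ is bounded by \eqref{eq:trace}. So $\rho$ is comparable to a constant $\rho_0$ on all of $\Sigma$. Also, $\Sigma$ has area comparable to $S^2$, and $\int_\Sigma\fr^{-2}=O(\ep^{-2})$.

Integrate \eqref{eq:area} over $\Sigma$. On the boundary circles in the caps, $\bar g$ differs negligibly from $g_F$, so the flux of $\rho$ is a negligible multiple of $\rho_0$. On the four circles $\{s=s_*\}$, it differs negligibly from $g_K$, and $\partial_s$ points into $\Sigma$. Up to a negligible multiple of $\rho_0$, we obtain
\[
2\lambda\int_\Sigma\rho=4\cdot2\pi\beta s_*^{p-1}\cdot\rho(s_*)\tr M .
\]
Since $\frac12\leq\beta s_*^{p-1}\leq1$, the claim follows from \eqref{eq:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
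Take $w=(2n+1)+i$ and let $n\to\infty$. For large $n$, Proposition~\ref{prop:einstein} gives an Einstein metric on $X$, and $X\cong X_{k,j}$ by Proposition~\ref{prop:topology}. The diameter of this metric is comparable to $S$. By Proposition~\ref{prop:sign}, its Einstein constant is positive, and the scale-invariant quantity $\lambda\cdot\operatorname{diam}^2$ is comparable to $(\log n)^{-2}$. This quantity tends to zero, so the metrics fall into infinitely many homothety classes.
\end{proof}

\end{document}
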